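\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thm-restate}
\usepackage[linesnumbered,algoruled,lined,noend]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\LE}{\mathrm{LE}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\head}[1]{\vspace{4pt}\noindent{\bf #1}}

\title{Loop-Erased Random Walk Without Storing the Path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a new algorithm for sampling loop-erased random walk on $\Z^d$. The usual way to obtain a sample that reaches distance $R$ is to run about $R^2$ steps of simple random walk, keeping the current path in memory so that loops can be detected. In dimensions two and three nearly all of these steps are eventually erased.

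We show that it is necessary neither to generate the erased steps nor to remember the path. For every fixed $d\ge2$, our algorithm prints the vertices of an exact sample in order. With high probability it uses $\polylog R$ time per vertex and $\polylog R$ bits of memory in total. Its expected running time is thus optimal up to logarithmic factors: $R^{5/4}\polylog R$ in the plane, and $R^{\beta+o(1)}$ in three dimensions, where $\beta\le5/3$ is the growth exponent. For $d\ge3$ we obtain similar bounds for the infinite loop-erased walk. The memory bound rests on the fact that a random walk which avoids a path can approach it only polylogarithmically many times at each scale.

As applications, we run Wilson's algorithm in wired domains of $\Z^2$ and $\Z^3$ in polylogarithmic time per revealed edge, and we sample the balanced bipartition, if any, induced by a uniform spanning tree of the $n$-vertex square grid in sublinear expected time $n^{5/8}\polylog n$.
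\end{abstract}

\section{Introduction}

Run a simple random walk on $\Z^d$ from the origin until it leaves the Euclidean ball of radius $R$, and delete each loop as it forms. The self-avoiding path $\gamma^R$ that remains is the \emph{loop-erased random walk} (LERW), introduced by Lawler~\cite{Law80}. Such paths are the branches of uniform spanning trees~\cite{Pem,Wil96}, and in the plane they converge to $\mathrm{SLE}_2$~\cite{LSW}.

The random walk takes about $R^2$ steps, but in low dimensions its loop erasure is far shorter. Writing $|\gamma|$ for the number of steps of a path,
\begin{equation}\label{eqGrowth}
\E|\gamma^R|=\Theta(R^{5/4})\quad(d=2),\qquad\qquad \E|\gamma^R|=R^{\beta+o(1)}\quad(d=3).
\end{equation}
The planar exponent is due to Kenyon~\cite{Ken}, and the estimate up to constants follows from~\cite{Law14} (see~\cite{BCK}). The exponent $\beta$ exists~\cite{Shi} and lies in $(1,5/3]$~\cite{Law99}. Its exact value is unknown, and the best estimates come from simulation.

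\head{Sampling Methods for Loop-Erased Walks.} Large simulations follow the definition. They generate every step of the random walk, and they keep the current loop erasure in a hash table~\cite{AD,Gra,Wil10}. This takes time about $R^2$ and memory at least proportional to $|\gamma^R|$. Wilson's estimate $\beta=1.62400\pm0.00005$, for example, required about $5\times10^{17}$ random walk steps~\cite{Wil10}.

Both costs look inherent. Any step of the walk might close a loop and erase most of the path. Moreover, LERW is not a Markov chain: the law of its next step is given by a harmonic function that vanishes on the whole of its past~\cite{Law91}. This raises two questions. Can LERW be sampled in time close to its length? Can it be sampled in much less memory than its length?

\subsection{Our Contributions}

We answer both questions affirmatively with one algorithm, which samples exactly. Throughout, algorithms use fair coin flips that cannot be reread unless they have been stored, and the output is write-only.

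\head{Loop-Erased Walk in a Ball.} Our main result is the following.

\begin{theorem}\label{thmMain}
Fix $d\ge2$. There is an algorithm that, given $R\ge2$, prints in order the vertices of a path with exactly the law of $\gamma^R$. With probability $1-e^{-\Omega(\log^2R)}$, it uses $\polylog R$ bits of memory and spends $\polylog R$ time on each vertex, including the first. Its expected running time is at most $\E|\gamma^R|\cdot\polylog R$.
\end{theorem}

\noindent By~\eqref{eqGrowth}, the expected time is $R^{5/4}\polylog R$ for $d=2$ and $R^{\beta+o(1)}$ for $d=3$. We know of no earlier sampler, exact or accurate in total variation, that runs in time $R^{2-\Omega(1)}$ or in memory $R^{o(1)}$. The procedure is Algorithm~\ref{algMain}. We prove it correct in Theorem~\ref{thmCorrect} and bound its resources in Theorem~\ref{thmResources}.

The memory bound also has a purely probabilistic consequence.

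\begin{corollary}\label{corInfo}
For fixed $d\ge2$ and every $k$, the mutual information between the first $k$ vertices of $\gamma^R$ and its remaining vertices is at most $\polylog R$.
\end{corollary}

\head{The Infinite Walk.} When $d\ge3$ the random walk is transient, so its entire trajectory has a loop erasure. This infinite path can be generated in the same way.

\begin{restatable}{theorem}{thmInfinite}\label{thmInfinite}
Fix $d\ge3$. There is an algorithm that runs forever and prints an exact sample of the infinite LERW on $\Z^d$. Almost surely, for all sufficiently large $n$, it produces the $n$th vertex using $\polylog n$ additional time and $\polylog n$ bits of memory.
\end{restatable}

\head{Branches of Spanning Trees.} For finite $D\subset\Z^d$, let $\partial D$ be the set of points outside $D$ with a neighbor in $D$. The \emph{wired} uniform spanning tree of $D$ is the uniform spanning tree of the graph in which all points outside $D$ are merged into one root. We can reveal any of its branches at a cost close to their size.

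\begin{restatable}{theorem}{thmWilson}\label{thmWilson}
Let $d\in\{2,3\}$, and let $D\subseteq\{1,\dots,N\}^d$ have connected complement in $\Z^d$. Given $\partial D$, and after $|\partial D|\polylog N$ preprocessing time, one can reveal the paths to the root from adaptively chosen vertices of an exact wired uniform spanning tree of $D$. Conditionally on the earlier queries, a query that reveals $k$ new edges takes expected time $(1+\E k)\polylog N$.
\end{restatable}

\head{Balanced Partitions.} The recombination chain used in redistricting~\cite{DDS} repeatedly draws a uniform spanning tree and looks for a \emph{balanced edge}, one whose removal leaves two parts of equal size. Cannon, Pankow, Pegden and Tucker-Foltz~\cite{CPPT} sample the outcome of such an attempt in expected linear time on a broad class of planar graphs. On the square lattice we can do this in sublinear time.

\begin{restatable}{theorem}{thmPartition}\label{thmPartition}
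Let $H$ be a connected subgraph of the $N\times N$ grid whose bounded faces are unit squares, given by its outer boundary walk of length $m$. In expected time $(m+N^{5/4})\polylog N$ one can exactly simulate the following experiment: draw a uniform spanning tree of $H$, and either report that it has no balanced edge or list the edges of $H$ between the two halves.
\end{restatable}

\noindent For the full grid on $n=N^2$ vertices, the bound is $n^{5/8}\polylog n$. It concerns one attempt; the probability that an attempt succeeds is unchanged.

\subsection{Related work}

\head{Simulating LERW and Spanning Trees.} Agrawal and Dhar~\cite{AD} discuss the tradeoff between time and memory in LERW simulation. The smallest memory they consider is that needed to hold the unerased steps, and Wilson's implementation~\cite{Wil10} uses the same order of storage. Whole spanning trees can be sampled approximately in nearly linear time~\cite{ALOVV}, but on a ball this costs at least $R^d$.

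\head{Local Access to Random Walks.} Generating a path by repeated bisection of time goes back to L\'evy's construction of Brownian motion. Goldreich, Goldwasser and Nussboim~\cite{GGN} and Biswas, Rubinfeld and Yodpinyanee~\cite{BRY} use bisection to answer queries about huge random objects. The closest work to ours is by Biswas, Pyne and Rubinfeld~\cite{BPR}, who report the position of a walk on an abelian Cayley graph at any requested time, with polylogarithmic cost and small statistical error. We use the same device of multinomial and hypergeometric step counts. These methods store more information with each query. Our task is to find the times that matter for loop erasure, and to show that almost everything generated can soon be forgotten.

\head{Bounding Boxes.} Nested boxes that are certain to contain a path are used in exact simulation of Brownian motion~\cite{BesPR}, and in Clisby's intersection test for self-avoiding walks~\cite{Cli}. They play the same role here. Our way of sampling step counts exactly, by rejection with increasing numerical precision, is also standard; see~\cite{BKPPT}.

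\section{Preliminaries}\label{secPrelim}

The dimension $d\ge2$ is fixed. Positive constants $c,C$ depend only on $d$ and may change between lines. Unless we say otherwise, distances are in the norm $\|\cdot\|=\|\cdot\|_\infty$, and $B(x,s)$ is the cube of lattice points within distance $s$ of $x$. Connectivity refers to nearest-neighbor edges. Time is counted in bit operations on a random-access machine, and $N\ge2$.

\subsection{Loop Erasure by Last Visits}

We use a standard equivalent description of loop erasure~\cite{Law91}. Given a walk $S[0,\tau]$, put $t_{-1}=-1$ and define
\begin{equation}\label{eqLast}
\gamma_i=S_{t_{i-1}+1},\qquad t_i=\max\{t\le\tau: S_t=\gamma_i\},
\end{equation}
stopping when $t_\ell=\tau$. Then $\LE(S[0,\tau])=(\gamma_0,\dots,\gamma_\ell)$.

\begin{lemma}\label{lemPrefix}
For each $i$, we have $\LE(S[0,t_i])=(\gamma_0,\dots,\gamma_i)$, and the walk visits none of these vertices during $(t_i,\tau]$.
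\end{lemma}
\begin{proof}
For $k\le i$, the last visit to $\gamma_k$ is at time $t_k\le t_i$. This is the second claim. It also shows that replacing $\tau$ by $t_i$ in~\eqref{eqLast} leaves $t_0,\dots,t_i$ unchanged.
\end{proof}

\subsection{Random Walk Estimates}

The transition probabilities of simple random walk satisfy the Gaussian bounds (see~\cite{Bar,LL})
\begin{align}
p_n(x,y)&\le Cn^{-d/2}e^{-c\|x-y\|^2/n} &&\text{for } n\ge1,\label{eqUpper}\\
p_n(x,y)+p_{n+1}(x,y)&\ge cn^{-d/2} &&\text{for } n\ge C \text{ and } \|x-y\|\le2\sqrt n.\label{eqLower}
\end{align}
We will need sets that are hard to approach without being hit. The constants $c_0$ and $\rho_0$ below depend only on $d$.

\begin{definition}
For an integer $\rho\ge\rho_0$, a set $\Gamma\subseteq\Z^d$ is \emph{$\rho$-thick} if a walk started at any $y$ with $\dist(y,\Gamma)\le\rho$ visits $\Gamma$ at some time in $[1,3\rho^2]$ with probability at least $c_0/\log\rho$.
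\end{definition}

\begin{restatable}{lemma}{lemThick}\label{lemThick}
For suitable $c_0$ and $\rho_0$, a set $\Gamma$ is $\rho$-thick in each of these cases:
\begin{enumerate}
\item[(a)] $d\in\{2,3\}$, and $\Gamma$ is connected with diameter at least $\rho$;
\item[(b)] every point of $\Gamma$ lies in a cube of side $\rho$ contained in $\Gamma$.
\end{enumerate}
\end{restatable}

\noindent The proof is in Appendix~\ref{appThick}. The next lemma is a discrete form of Khasminskii's lemma.

\begin{lemma}\label{lemTail}
Suppose that, from every starting state, a Markov chain makes at most $M$ expected visits to a set during the times $0,\dots,n$, where $M$ is a positive integer. Then it makes more than $2Mk$ such visits with probability at most $2^{-k}$.
\end{lemma}
\begin{proof}
The case $k=1$ is Markov's inequality. For larger $k$, use induction and the strong Markov property at visit number $2M(k-1)+1$.
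\end{proof}

\subsection{Wilson's Algorithm and Duality}

Wilson's algorithm~\cite{Wil96} grows a tree from a root. At each stage it chooses a vertex, runs a random walk from there until it hits the tree, and adds the loop erasure. Each choice may depend on the earlier stages. The completed tree is uniform, so stopping early reveals some of the branches of a uniform tree. We also use planar duality: the edges of a connected plane graph that are not crossed by a uniform spanning tree of its dual form a uniform spanning tree.

\section{Overview of Algorithm and Analysis}\label{secOverview}

We treat a slightly more general problem. A walk $S$ starts at $x_0\in D\subseteq\{1,\dots,N\}^d$ and stops at the first time $\tau$ that it lies in the \emph{target} $A=\Z^d\setminus D$. We want to print $\gamma=\LE(S[0,\tau])$.

Let $T=2^L$ be the least power of two with $T\ge N^3$ and $L\ge L_0$, where $L_0$ is a large constant. A probability is \emph{negligible} if it is at most $Ce^{-cL^2}$. Multiplying by $\poly(T)$ preserves this property. From any point of $D$ the walk reaches $A$ within $N^2$ steps with probability at least $c$, so the event $\tau\ge T$ is negligible.

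A \emph{block of level $j$} is a time interval $[a,a+2^j)\subseteq[0,T)$ with $a$ a multiple of $2^j$. Its \emph{label} consists of its \emph{anchor} $S_a$ and the number of steps in each of the $2d$ directions between times $a$ and $a+2^j$. To \emph{split} a block is to replace it by its two halves and sample their labels. Put
\[
r_0=0,\qquad r_j=25L\cdot2^{\lceil j/2\rceil}\quad(j\ge1).
\]
We will arrange that, during a block of level $j$, the walk is certain to stay in $B(S_a,r_j)$, which we call the block's \emph{cube}. This changes the law of the walk by a negligible amount. We cancel the change exactly by occasionally drawing the whole walk from a correcting law $\QQ'$.

The target is accessed through a \emph{proximity test}. Given $y\in D\cup\partial D$ and a level $j$, the test must accept if $\dist(y,A)\le r_j$ and reject if $\dist(y,A)>2r_j$. To test a block, we apply this to its anchor and level.

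\begin{algorithm}[ht]
\caption{\label{algMain}Prints a loop-erased random walk.}
\KwIn{$N$, a starting point $x_0$, and a proximity test for $A$.}
\KwOut{The vertices of $\gamma$, in order.}
with probability $2^{-L^2}$, draw $S[0,T]$ from $\QQ'$, finish explicitly, and stop\;\label{linRare}
$\mathcal L\gets$ the list containing the single block $[0,T)$, with a sampled label\;
\tcp{Phase I: find $\tau$}
\While{\texttt{true}}{
  $I\gets$ the first block of $\mathcal L$ that the test accepts\;
  \lIf{there is none}{split all blocks to level $0$, finish explicitly, and stop}\label{linOverflow}
  \leIf{$I$ has level $0$}{exit the loop}{split $I$}
}
delete all blocks after $I$\;
\tcp{Phase II: follow last visits}
\While{$\mathcal L$ is not empty}{
  $x\gets$ the anchor of the first block of $\mathcal L$; print $x$\;
  \While{\texttt{true}}{
    $I\gets$ the last block of $\mathcal L$ whose cube contains $x$\;
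    \leIf{$I$ has level $0$}{exit the inner loop}{split $I$}
  }
  delete $I$ and all blocks before it\;
}
\end{algorithm}

In Algorithm~\ref{algMain}, to \emph{finish explicitly} is to continue the fully generated walk until it has hit $A$, and then erase its loops in the usual way.

Phase II carries out~\eqref{eqLast}. It jumps over each loop, opening only blocks that might contain the current vertex. A random walk spends at most about $s^2$ time in a cube of radius $s$, up to logarithms. So few blocks of each level need to be opened for any one vertex.

The main issue is memory. Blocks in the past are deleted. However, a search may split a block far in the future and find that it misses $x$. We must keep the resulting pieces, since resampling them could produce a return to $x$. Such pieces might seem to accumulate along the whole path. But each of them records a moment when the future walk comes near the printed path, and by Lemma~\ref{lemPrefix} the future walk never hits that path. For $d\le3$, each approach has a fair chance of causing a hit, so there can be only a few. For $d\ge4$, the past of the walk is too sparse to be approached often.

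Sections~\ref{subSplitting}--\ref{subResources} prove the two statements from which Theorem~\ref{thmMain} follows.

\begin{restatable}{theorem}{thmCorrect}\label{thmCorrect}
The output of Algorithm~\ref{algMain} has exactly the law of $\gamma$.
\end{restatable}

\begin{restatable}{theorem}{thmResources}\label{thmResources}
Suppose that $A$ is $\rho$-thick for all $\rho\ge\rho_0$, and that the proximity test takes $\poly(L)$ time. Except with negligible probability, Algorithm~\ref{algMain} spends $\poly(L)$ time on each vertex and uses $\poly(L)$ memory beyond any data stored for the test. Its expected running time is at most $(1+\E|\gamma|)\poly(L)$.
\end{restatable}

\noindent Sections~\ref{subInfinite}--\ref{subPartition} then treat the infinite walk, spanning trees and partitions.

\section{Algorithm}\label{secAlgorithm}

\subsection{Splitting Blocks}\label{subSplitting}

Let $\PP$ be the law of the simple random walk $S[0,T]$. It can be generated by $T$ random choices. First choose the multinomial step counts of $[0,T)$. Then split each of the $T-1$ blocks of positive level, parents before children. If a block of level $j$ has counts $(n_e)$, indexed by directions $e$, the counts $(x_e)$ of its first half are those of $2^{j-1}$ steps drawn without replacement. They determine the labels of both halves.

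Call the first choice \emph{tame} if every count is within $L\sqrt T$ of $T/(2d)$. Call a split at level $j$ tame if $|x_e-n_e/2|\le L2^{j/2}$ for all $e$. A walk is tame if all $T$ choices are. Hoeffding's inequality holds both with and without replacement~\cite{Hoe}. So, whatever the earlier choices, each choice fails to be tame with probability at most
\[
\eta=4d\,e^{-2L^2}.
\]

\begin{lemma}\label{lemCube}
In a tame walk, every block of level $j$ has $|n_e-2^j/(2d)|\le5L2^{j/2}$ for all $e$, and the walk stays in the block's cube throughout the block.
\end{lemma}
\begin{proof}
The first claim holds at level $L$. If it holds for a block of level $j$, then each half has deviation at most $(\frac52+1)L2^{j/2}\le5L2^{(j-1)/2}$. Consequently the displacement across any block of level $i$ is at most $10L2^{i/2}$. If $t\in[a,a+2^j)$, then $[a,t)$ is a disjoint union of blocks with distinct levels below $j$. Hence $\|S_t-S_a\|\le10L\sum_{i<j}2^{i/2}\le r_j$.
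\end{proof}

Let $\QQ$ be the law obtained by conditioning each choice, as it is made, to be tame. These are the choices that Algorithm~\ref{algMain} uses after Line~\ref{linRare}. They can be sampled quickly, as we show in Appendix~\ref{appSplit}.

\begin{restatable}{lemma}{lemSplit}\label{lemSplit}
Each choice of $\QQ$ can be sampled exactly, in time that exceeds $(kL)^C$ with probability at most $2^{-k}$ for every integer $k\ge1$.
\end{restatable}

\begin{lemma}\label{lemMixture}
Let $\delta=2^{-L^2}$. There is a probability law $\QQ'$, which can be sampled exactly in expected time $\poly(T)$, such that
\[
\PP=(1-\delta)\QQ+\delta\QQ'.
\]
In particular, $\QQ\le2\PP$.
\end{lemma}
\begin{proof}
Conditioning multiplies the probability of each choice by at most $(1-\eta)^{-1}$. For large $L_0$ we have $(1-\eta)^T\ge1-\eta T\ge1-\delta$. Thus $(1-\delta)\QQ\le\PP$, and $\QQ'=(\PP-(1-\delta)\QQ)/\delta$ is a probability law.

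Fix an order for the $T$ choices, parents first. Each choice has at most $(T+1)^{2d}$ values. The probabilities of any initial sequence of choices under $\PP$ and $\QQ$ are rational numbers that can be computed exactly in time $\poly(T)$, finding each normalizing constant by enumeration. The same is then true under $\QQ'$. So we can sample $\QQ'$ one choice at a time from its conditional distributions.
\end{proof}

\subsection{Correctness}

\thmCorrect*
\begin{proof}
Suppose the algorithm passes Line~\ref{linRare}. Each split uses fresh randomness and depends only on the label being split. We may therefore imagine that a walk $S[0,T]$ was drawn from $\QQ$ in advance, and that splits merely reveal its labels. By Lemma~\ref{lemMixture}, the walk has law $\PP$ once both outcomes of Line~\ref{linRare} are counted. It remains to check that the algorithm always prints its loop erasure. This is clear when it finishes explicitly.

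In Phase I, if $\tau<T$, the block containing $\tau$ is accepted, by Lemma~\ref{lemCube}. So the scan never reaches a block that begins after $\tau$, and all tested anchors lie in $D\cup\partial D$. A block of level $0$ is accepted exactly when its anchor is in $A$. Hence Phase I ends with $I=\{\tau\}$ if $\tau<T$, and it stops on Line~\ref{linOverflow} otherwise.

For Phase II, we claim that $\mathcal L$ partitions $(t_{i-1},\tau]$ at the start of round $i$, counting from $i=0$. If so, the algorithm prints $\gamma_i$. When the inner loop ends, $I$ is a single time at which the walk is at $\gamma_i$, and no later block has $\gamma_i$ in its cube. By Lemma~\ref{lemCube}, $I=\{t_i\}$. The deletion then establishes the claim for round $i+1$.
\end{proof}

\subsection{Counting Close Approaches}\label{subApproach}

In this subsection $S$ is an ordinary simple random walk and $1\le j\le L$. A \emph{$j$-time} is a multiple of $2^j$ in $[0,T)$. We call a $j$-time $a$ \emph{close} to a set $\Gamma$ if $\dist(S_a,\Gamma)\le2r_j$. The positions at successive $j$-times form a Markov chain. We often use the bounds $2^j\le r_j^2\le CL^22^j$, and we take $L_0$ large enough that $r_j\ge\rho_0$.

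\begin{lemma}\label{lemBall}
Except with negligible probability, for all $j$, $x$ and integers $s\ge2^{j/2}$, the walk lies in $B(x,s)$ at no more than $CL^3s^2/2^j$ of the $j$-times.
\end{lemma}
\begin{proof}
Start the walk anywhere. By~\eqref{eqUpper}, the probability of being in $B(x,s)$ at time $n\ge1$ is at most $\min\{1,C(s^2/n)^{d/2}\}\le Cs^2/n$. Summing over $j$-times gives
\begin{equation}\label{eqMean}
\E\,\#\{j\text{-times }a: S_a\in B(x,s)\}\le CLs^2/2^j.
\end{equation}
Lemma~\ref{lemTail} with $k=L^2$ proves the bound for one cube. The bound is trivial if $s>\sqrt T$, since there are only $T/2^j$ times to count. Among smaller cubes, only $\poly(T)$ can be reached by time $T$. A union bound finishes the proof.
\end{proof}

\begin{lemma}\label{lemAvoid}
Fix $j$ and $u<T$. Let $\Gamma$ be a $2r_j$-thick set determined by $S[0,u]$, and let $\sigma$ be the first time after $u$ at which the walk is in $\Gamma$. Conditionally on $S[0,u]$, except with negligible probability, at most $CL^5$ of the $j$-times in $[u,\sigma]$ are close to $\Gamma$.
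\end{lemma}
\begin{proof}
Let $a_1$ be the first close $j$-time that is at least $u$, and let $a_{k+1}$ be the first one greater than $a_k+12r_j^2$. These are stopping times. Given the walk up to $a_k$, thickness gives probability at least $c/L$ of hitting $\Gamma$ in the next $12r_j^2$ steps, and a hit forces $\sigma<a_{k+1}$. So the probability that $a_{k+1}$ exists and is at most $\sigma$ is at most $(1-c/L)^k$. This is negligible for $k=L^3$. The intervals $[a_k,a_k+12r_j^2]$ cover all close $j$-times from $u$ on, and each contains at most $CL^2$ of them.
\end{proof}

We can now prove the estimate that controls memory. Let $\Gamma_u$ be the vertex set of $\LE(S[0,u])$, and let $\sigma_u\le\infty$ be the first time after $u$ at which the walk is in $\Gamma_u$.

\begin{lemma}\label{lemPast}
Except with negligible probability, for all $j$ and all $u<T$, at most $CL^{11}$ of the $j$-times in $[u,\sigma_u]$ are close to $\Gamma_u$.
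\end{lemma}

\noindent Because the statement holds for all $u$ at once, we may apply it at the times $t_i$, although they are not stopping times.

\begin{proof}
By a union bound it suffices to fix $j$ and $u$.

Suppose $d\le3$. If $\Gamma_u$ has diameter at least $2r_j$, it is $2r_j$-thick by Lemma~\ref{lemThick}(a), and Lemma~\ref{lemAvoid} applies. Otherwise the walk is in $B(x_0,4r_j)$ at every close $j$-time, and Lemma~\ref{lemBall} applies. Either way the count is at most $CL^5$.

Suppose $d\ge4$, and put $\rho=3r_j$. Let $X$ be the set of positions at $j$-times up to $u$. Except with negligible probability the walk is tame, so every point of $S[0,u]$ is within $r_j$ of $X$. It is then enough to count the $j$-times from $u$ on at which the walk lies in
\[
U=\bigcup_{z\in X}B(z,\rho).
\]
Condition on $S[0,u]$. By Lemma~\ref{lemBall}, outside a negligible set of such histories,
\begin{equation}\label{eqSparse}
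|X\cap B(y,2^k\rho)|\le CL^54^k\qquad\text{for all }y\in\Z^d\text{ and integers }k\ge0.
\end{equation}

Let $g(y,z)$ be the expected number of $j$-times that a walk from $y$ spends in $B(z,\rho)$, and write $\Delta=\|y-z\|$. By~\eqref{eqMean}, $g(y,z)\le CL^3$. If $\Delta\ge2\rho$, then~\eqref{eqUpper} gives
\[
g(y,z)\le C\rho^d\sum_{i\ge1}\min\{\Delta^{-d},(i2^j)^{-d/2}\}\le\frac{C\rho^d\Delta^{2-d}}{2^j}\le CL^2\Big(\frac\rho\Delta\Big)^{d-2}.
\]
As $d\ge4$, in all cases $g(y,z)\le CL^3\min\{1,\rho^2/\Delta^2\}$.

Fix $y$, and group the points $z\in X$ by the least $k\ge0$ with $\Delta\le2^k\rho$. By~\eqref{eqSparse}, each group contributes at most $CL^8$ to $\sum_zg(y,z)$. Since $|X|\le T$, the groups with $k>L$ together contribute at most $CL^3T4^{-L}$. So, from any starting point, the expected number of $j$-times spent in $U$ is at most $CL^9$. Apply Lemma~\ref{lemTail} with $k=L^2$, starting at the first $j$-time that is at least $u$.
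\end{proof}

\subsection{Time and Memory}\label{subResources}

\thmResources*
\begin{proof}
The algorithm finishes explicitly with negligible probability, and doing so takes expected time $\poly(T)$. Consider the remaining runs.

Put $K=CL^{11}$. We apply Lemma~\ref{lemAvoid} with $u=0$ and $\Gamma=A$, then Lemma~\ref{lemBall}, then Lemma~\ref{lemPast}. Since $\QQ\le2\PP$, the following hold at every level $j\ge1$ except with negligible probability.
\begin{enumerate}
\item At most $K$ of the $j$-times in $[0,\tau]$ are close to $A$.
\item For each $x$, at most $K$ of the $j$-times are close to $\{x\}$.
\item For each $i\ge1$, at most $K$ of the $j$-times in $(t_{i-1},\tau]$ are close to $\{\gamma_0,\dots,\gamma_{i-1}\}$.
\end{enumerate}
For (3) we took $u=t_{i-1}$. Lemma~\ref{lemPrefix} identifies $\Gamma_u$ and shows that $\sigma_u>\tau$.

By (1), Phase I makes at most $LK$ splits. By (2), so does each round of Phase II. We next bound the length of $\mathcal L$ during round $i$. Every listed block other than $[0,T)$ is a half of a block that has been split and that meets $(t_{i-1},\tau]$. Consider such split blocks of level $j$. At most $K$ were split in Phase I, and at most $K$ in the current round. Any other was split in a round $k<i$, so its anchor is within $r_j$ of $\gamma_k$. At most one of these begins at or before $t_{i-1}$, and (3) bounds the rest by $K$. Therefore
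\[
|\mathcal L|\le1+2L(3K+1)
\]
at all times.

A block takes $O(L)$ bits to store, and each search is a scan of $\mathcal L$. By Lemma~\ref{lemSplit} with $k=L^2$, every split takes $\poly(L)$ time and space, except with negligible probability. This proves the bounds on memory and on the time per vertex.

There are never more than $T$ splits or $T$ blocks, and each split has expected cost $\poly(L)$ given the past. So the exceptional runs add only $O(1)$ to the expected time. The other runs use $(1+|\gamma|)\poly(L)$ scans and splits. Since $\QQ\le2\PP$, the expected time is as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Let $A$ be the complement of the ball, translated so that the ball lies in $\{1,\dots,N\}^d$ with $N=\Theta(R)$. Each point of $A$ is the corner of an orthant contained in $A$, so Lemma~\ref{lemThick}(b) applies. A cube meets $A$ exactly when one of its corners does, which gives the proximity test. Now use Theorems~\ref{thmCorrect} and~\ref{thmResources}.
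\end{proof}

\begin{proof}[Proof of Corollary~\ref{corInfo}]
Let $W$ be the state of the algorithm just after it prints the $k$th vertex, or an empty state if it has already stopped. Later output depends only on $W$ and fresh coins. So the mutual information is at most the entropy of $W$. The state can be described by the list $\mathcal L$ or, after an explicit finish, by the rest of the path. This takes $\poly(L)$ bits except with negligible probability, and always at most $\poly(T)$ bits. Its expected length, and hence its entropy, is $\poly(L)$.
\end{proof}

\subsection{The Infinite Walk}\label{subInfinite}

To find a last visit in an infinite walk, we must know that the distant future stays away. We build this guarantee into the mixture of Lemma~\ref{lemMixture}.

\thmInfinite*
\begin{proof}
Let \emph{epoch $k$} consist of the steps between times $2^k$ and $2^{k+1}$. Write $\PP_k$ and $\QQ_k$ for the laws of Section~\ref{subSplitting} with $L=k$. The epoch has a \emph{far start} if $\|S_{2^k}\|\ge2^{k/3}$. Let $F_k$ be the event that the epoch avoids $B_k=B(0,2^{k/4})$ and that the next epoch has a far start.

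From any point, the next start is far with probability $1-O(2^{-k/2})$, by~\eqref{eqUpper}. A walk from $x$ ever hits $B(0,s)$ with probability at most $C(s/\|x\|)^{d-2}$ for $s\ge1$~\cite{LL}. So from a far start, $F_k$ fails with probability $O(2^{-k/12})$, under $\PP_k$ and hence under $\QQ_k$. For all $k$ beyond a constant $k_0\ge2$, it follows that
\[
(1-k^{-2})\,\QQ_k(\,\cdot\mid F_k)\le\PP_k.
\]
Give each epoch $k>k_0$ an independent coin with heads probability $k^{-2}$. From a far start, use $\QQ_k(\,\cdot\mid F_k)$ on tails, and the normalized difference of the two sides above on heads. From any other start, and before epoch $k_0+1$, use the ordinary walk. The result is exactly a simple random walk.

The probability of no heads after epoch $m\ge k_0$ is $\prod_{k>m}(1-k^{-2})=m/(m+1)$. So we can first sample the position of the last head, if any, and then the earlier coins. Generate epochs explicitly until we have passed the last head and reached a far start. This almost surely takes finite time. Put the times generated so far in $\mathcal L$ as blocks of level $0$. Every later epoch has a far start and satisfies $F_k$.

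To \emph{open} a later epoch, sample its top label from $\QQ_k$ and check its endpoint. Then use the search of Phase I to check that it avoids $B_k$. Start the epoch afresh if a check fails, and otherwise append its blocks to $\mathcal L$. The $n$th vertex has norm at most $n$, so no later epoch with $2^{k/4}\ge n$ visits it. We therefore open all epochs up to $4\log_2n$ and then perform a round of Phase II. This finds the true last visit, so the output is exact.

For the costs, consider an attempt to open epoch $k$. At levels with $2r_j\le2^{k/4}$, the cube $B_k$ is $2r_j$-thick, so Lemma~\ref{lemAvoid} bounds the number of splits. At the other levels Lemma~\ref{lemBall} does. By Borel--Cantelli, almost surely every sufficiently late epoch opens on the first attempt using $\poly(k)$ splits, and each of its splits takes time $\poly(k)$. Likewise, the conclusions of Lemmas~\ref{lemBall} and~\ref{lemPast} hold for $S[0,2^L]$ for all large $L$.

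For large $n$, take $L=\lceil4\log_2n\rceil+1$. The blocks of all open epochs are blocks of $[0,2^L)$, and their cubes are no larger than those for this $L$. The counting in Theorem~\ref{thmResources} now applies, with the splits made while opening epochs in place of Phase I. The initial explicit part adds only a finite amount that does not depend on $n$.
\end{proof}

\subsection{Revealing Branches of a Spanning Tree}\label{subWilson}

\thmWilson*
\begin{proof}
Run Wilson's algorithm, using Algorithm~\ref{algMain} for each branch. The target $A$ is the complement of $D$ together with the branches already revealed. It is infinite and connected, so Lemma~\ref{lemThick}(a) applies. We need only supply the proximity test.

Store the points of $\partial D$ and of the revealed branches. For a tested point $y$, the distance to the stored set equals $\dist(y,A)$. Indeed, if $y\notin A$, follow a coordinatewise monotone path from $y$ to a nearest point of $A$; its first point in $A$ is stored. If $y\in A$, then $y$ itself is stored.

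For each $j\ge1$, tile $\Z^d$ by cells with $r_j$ points on a side, and keep the cells that contain a stored point in a balanced search tree. Accept $(y,j)$ if one of the at most $3^d$ cells meeting $B(y,r_j)$ is present. These cells lie in $B(y,2r_j)$, so the test is valid. At level $0$ we look up $y$ itself. Tests and insertions take $\poly(L)$ time, and Theorems~\ref{thmCorrect} and~\ref{thmResources} finish the proof.
\end{proof}

\subsection{Balanced Partitions in Sublinear Time}\label{subPartition}

We first show that the branches from an entire row of the plane are small in total. We use the following result of Barlow and Masson~\cite[Theorem 1.1]{BM}, combined with~\eqref{eqGrowth}.

\begin{theorem}[\cite{BM}]\label{thmBM}
Let $U\subset\Z^2$ be connected, with every component of its complement infinite. Suppose each point of $U$ is within Euclidean distance $h$ of the complement. If $M$ is the length of the loop erasure of a walk from a point of $U$ stopped on leaving $U$, then $\Pr(M>\lambda h^{5/4})\le2e^{-c\lambda}$ for all $\lambda\ge0$.
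\end{theorem}

\begin{lemma}\label{lemRow}
Let $D\subseteq\{1,\dots,N\}^2$ have connected complement. In the wired uniform spanning tree of $D$, the union of the paths to the root from all points of one row has expected size $O(N^{5/4}\log^3N)$.
\end{lemma}
\begin{proof}
Translate vertically so that the row consists of the points $(k,0)$. Run Wilson's algorithm from its points in $D$, in decreasing order of the largest power of two $r$ that divides $k$. At most $N/r$ points have a given $r$. So it suffices to show that each such point adds $O(rN^{1/4}\log^2N)$ edges in expectation.

Condition on the current target $A$. It contains every $(k,0)$ with $2r\mid k$, so each point of the row is within $r$ of $A$. Let $Y_t$ be the vertical coordinate of the new walk, and let $V$ count its visits to the row before it hits $A$. Put $\rho=\max\{r,\rho_0\}$. In the $3\rho^2$ steps following a visit, the walk hits $A$ with probability at least $c/\log N$, by Lemma~\ref{lemThick}(a). In the same period it makes at most $C\rho$ expected visits to the row. Hence $\E V\le Cr\log N$.

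The process $|Y_t|-\frac12\#\{s<t:Y_s=0\}$ is a martingale. Optional stopping gives, for integers $h\ge1$,
\begin{equation}\label{eqHeight}
\Pr\Big(\max_{t\le\tau}|Y_t|\ge h\Big)\le\frac{\E V}{2h}\le\frac{Cr\log N}{h}.
\end{equation}
Let $h_*\le2N$ be the least power of two exceeding $\max_{t\le\tau}|Y_t|$. Summing~\eqref{eqHeight} over powers of two shows that $\E h_*^{5/4}\le CrN^{1/4}\log N$.

For a fixed $h$, let $U$ be the component of the starting point in $\{(k,y)\notin A:|y|<h\}$. The set $A\cup\{|y|\ge h\}$ is connected, so the complement of $U$ is connected, and Theorem~\ref{thmBM} applies. When $h_*=h$, the new branch is the loop erasure of the walk stopped on leaving $U$. So the probability that $h_*=h$ and the branch is longer than $Ch^{5/4}\log N$ is at most $N^{-3}$. No branch is longer than $N^2$. The expected length is therefore at most $C\log N\cdot\E h_*^{5/4}+O(1)$, as required.
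\end{proof}

To decide which branches to reveal, we use the region tree of~\cite{CPPT} and their observation that only its central region needs refinement. We include the short justification.

\thmPartition*
\begin{proof}
Identify unit squares with points of the dual lattice, and let $D$ be the set of bounded faces of $H$. The other squares lie in the outer face, so they form a connected set. Up to loops, the dual of $H$ is the wired graph of $D$. We reveal branches of its uniform spanning tree using Theorem~\ref{thmWilson}. As before, $A$ consists of the squares outside $D$ and the revealed squares. Let $H'$ be $H$ without the edges crossed by revealed branches. The final primal tree is contained in $H'$.

Consider an edge of $H'$. If the squares on both sides are in $A$, its dual is a loop or closes a cycle in the revealed dual tree. The edge is then a bridge of $H'$. Otherwise it borders an unrevealed face, all four of whose edges lie in $H'$, so it is not a bridge. Call the components left after deleting the bridges \emph{regions}. Each region is a single vertex, or the vertex set of a maximal family of unrevealed faces connected through shared corners. The bridges join the regions in a tree.

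If a bridge has half of the vertices on each side, it is the balanced edge. The cut is then read off from the dual cycle that this edge closes. Otherwise, one region $Z$ lies on the larger side of every bridge. Any edge of the final tree that is not inside $Z$ cuts off fewer than half of the vertices. So if $Z$ is a single vertex, there is no balanced edge.

In the remaining case, the faces of $Z$ occupy an interval of rows. Reveal the branches from all squares of $D$ in the middle row, and repeat. Old bridges keep their two sides, so the new central region, if there is one, lies inside $Z$. Its faces are all above the revealed row or all below it. The interval thus at least halves, and we finish in $O(\log N)$ rounds. By Lemma~\ref{lemRow}, applied to the unrevealed faces in each round, the expected number of revealed faces is $O(N^{5/4}\log^4N)$.

It remains to compute the regions and their sizes without visiting every vertex. Suppose $w$ faces have been revealed. Sorting the boundary edges by row lets us test membership in $D$ and in $H$ in $\polylog N$ time. Mark each vertex of $H$ that is a corner of a square in $A$. There are $O(m+w)$ marked vertices, and they include the endpoints of all bridges and deleted edges. Each maximal horizontal run of unmarked vertices lies in one region and has a marked vertex next to each end. Replace it by one node, weighted by its length. Merging the sorted nodes of consecutive rows lists all $O(m+w)$ adjacencies. A graph search now finds the regions, their sizes and $Z$ in time $(m+w)\polylog N$. Summing over the rounds proves the theorem.
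\end{proof}

\section{Future Directions}

We have neither optimized the powers of the logarithm nor implemented the algorithm, so we make no claim about the radius at which it overtakes direct simulation. It would be interesting to know whether constant expected time per vertex is possible, and what the least possible memory is.

Theorem~\ref{thmInfinite} leaves out the plane. There the infinite LERW is the loop erasure of a walk conditioned never to return to the origin, whose steps are no longer exchangeable. The same obstacle arises for walks conditioned on their exit point.

Finally, our method relies on a simple process that underlies the curve. One can ask whether other simple lattice curves, such as the critical Ising interface, can also be generated with polylogarithmic memory.

\begin{thebibliography}{99}\small
\bibitem{AD} H. Agrawal and D. Dhar. Distribution of sizes of erased loops of loop-erased random walks in two and three dimensions. \emph{Phys. Rev. E} 63, 2001.
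\bibitem{ALOVV} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, and T.-D. Vuong. Log-concave polynomials IV: approximate exchange, tight mixing times, and near-optimal sampling of forests. \emph{STOC}, 2021.
\bibitem{Bar} M. T. Barlow. \emph{Random Walks and Heat Kernels on Graphs}. Cambridge University Press, 2017.
\bibitem{BCK} M. T. Barlow, D. A. Croydon, and T. Kumagai. Subsequential scaling limits of simple random walk on the two-dimensional uniform spanning tree. \emph{Ann. Probab.} 45, 2017.
\bibitem{BM} M. T. Barlow and R. Masson. Exponential tail bounds for loop-erased random walk in two dimensions. \emph{Ann. Probab.} 38, 2010.
\bibitem{BesPR} A. Beskos, S. Peluchetti, and G. Roberts. $\varepsilon$-strong simulation of the Brownian path. \emph{Bernoulli} 18, 2012.
\bibitem{BPR} A. S. Biswas, E. Pyne, and R. Rubinfeld. Local access to random walks. \emph{ITCS}, 2022.
\bibitem{BRY} A. S. Biswas, R. Rubinfeld, and A. Yodpinyanee. Local access to huge random objects through partial sampling. \emph{ITCS}, 2020.
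\bibitem{BKPPT} K. Bringmann, F. Kuhn, K. Panagiotou, U. Peter, and H. Thomas. Internal DLA: efficient simulation of a physical growth model. \emph{ICALP}, 2014.
\bibitem{CPPT} S. Cannon, T. Pankow, W. Pegden, and J. Tucker-Foltz. Sampling tree-weighted partitions without sampling trees. arXiv:2508.11130, 2025.
\bibitem{Cli} N. Clisby. Efficient implementation of the pivot algorithm for self-avoiding walks. \emph{J. Stat. Phys.} 140, 2010.
\bibitem{DDS} D. DeFord, M. Duchin, and J. Solomon. Recombination: a family of Markov chains for redistricting. \emph{Harvard Data Science Review} 3, 2021.
\bibitem{GGN} O. Goldreich, S. Goldwasser, and A. Nussboim. On the implementation of huge random objects. \emph{SIAM J. Comput.} 39, 2010.
\bibitem{Gra} P. Grassberger. Scaling of loop-erased walks in 2 to 4 dimensions. \emph{J. Stat. Phys.} 136, 2009.
\bibitem{Hoe} W. Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58, 1963.
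\bibitem{Ken} R. Kenyon. The asymptotic determinant of the discrete Laplacian. \emph{Acta Math.} 185, 2000.
\bibitem{Law80} G. F. Lawler. A self-avoiding random walk. \emph{Duke Math. J.} 47, 1980.
\bibitem{Law91} G. F. Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.
\bibitem{Law99} G. F. Lawler. Loop-erased random walk. In \emph{Perplexing Problems in Probability}. Birkh\"auser, 1999.
\bibitem{Law14} G. F. Lawler. The probability that planar loop-erased random walk uses a given edge. \emph{Electron. Commun. Probab.} 19, 2014.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LSW} G. F. Lawler, O. Schramm, and W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.} 32, 2004.
\bibitem{Pem} R. Pemantle. Choosing a spanning tree for the integer lattice uniformly. \emph{Ann. Probab.} 19, 1991.
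\bibitem{Shi} D. Shiraishi. Growth exponent for loop-erased random walk in three dimensions. \emph{Ann. Probab.} 46, 2018.
\bibitem{Wil96} D. B. Wilson. Generating random spanning trees more quickly than the cover time. \emph{STOC}, 1996.
\bibitem{Wil10} D. B. Wilson. The dimension of loop-erased random walk in 3D. arXiv:1008.1147, 2010.
\end{thebibliography}

\appendix
\section{Appendix: Deferred proofs}

\subsection{Proof of Lemma~\ref{lemThick}}\label{appThick}

\lemThick*
\begin{proof}
Let the walk start at $y$, and choose $z_0\in\Gamma$ within distance $\rho$ of $y$.

(a) Some point of $\Gamma$ is at distance at least $\rho/2$ from $z_0$. By connectivity, for each integer $0\le k\le\rho/2$ there is $z_k\in\Gamma$ with $\|z_k-z_0\|=k$. Then $\|z_k-z_l\|\ge|k-l|$. Let $V$ count the visits to these points during $[1,3\rho^2]$. Summing~\eqref{eqLower} over the points and over times from $\rho^2$ to $2\rho^2$ gives $\E V\ge c\rho^{3-d}$.

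By~\eqref{eqUpper}, the expected number of visits to $z_l$ within $3\rho^2$ steps from $z_k$ is at most $C\log\rho$ if $d=2$, and at most $C/(1+|k-l|)$ if $d=3$. In both cases the sum over $l$ is at most $C\rho^{3-d}\log\rho$. The strong Markov property at the first visit gives $\E V\le\Pr(V>0)\cdot C\rho^{3-d}\log\rho$. Hence $\Pr(V>0)\ge c/\log\rho$.

(b) The cube containing $z_0$ has at least $\rho^d$ points, all within $2\rho$ of $y$. By~\eqref{eqLower}, the walk is in this cube at time $\rho^2$ or $\rho^2+1$ with probability at least $c$.
\end{proof}

\subsection{Proof of Lemma~\ref{lemSplit}}\label{appSplit}

\lemSplit*
\begin{proof}
We must sample an integer vector $x$ with a prescribed sum, with each coordinate within $L2^{j/2}$ of a given center, and with probability proportional to a weight $w(x)$. For a split, the center is $(n_e/2)$ and $w(x)=\prod_e\binom{n_e}{x_e}$. For the first choice, $j=L$, each coordinate of the center is $T/(2d)$, and $w(x)=\prod_e1/x_e!$. Impossible vectors have weight zero. In both cases, a vector $x^*$ that rounds each coordinate of the center up or down and has the correct sum maximizes $w$.

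Choose the first $2d-1$ coordinates uniformly from their ranges, and let the sum determine the last. Reject if it is out of range, and otherwise accept with probability $w(x)/w(x^*)$. An accepted vector has the required law.

We claim that a trial succeeds with probability at least $cL^{-4d}$. If $2^{j/2}<20dL$, each range has $O(L^2)$ points, so $x^*$ itself is proposed with at least this probability. Otherwise, Lemma~\ref{lemCube} shows that every coordinate of the center is at least $2^j/(8d)$. With probability at least $cL^{-2d}$, each freely chosen coordinate is within $2^{j/2}/(2d)$ of its center. All coordinates are then within $2^{j/2}$ of their centers, and Stirling's formula gives $w(x)/w(x^*)\ge c$. This proves the claim.

To accept with exactly the right probability, reveal the bits of a uniform number in $[0,1]$ while computing $w(x)/w(x^*)$ to increasing precision. The comparison needs more than $b$ bits with probability $O(2^{-b})$. For $n\le T$, we can compute $\log n!$ to additive error $O(2^{-b})$ in time $\poly(b,L)$: multiply directly if $n\le b$, and otherwise take $b$ terms of Stirling's series. So $b$ bits of the ratio cost $\poly(b,L)$ time. The number of trials and the number of bits used in each trial both have geometric tails, which gives the stated bound.
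\end{proof}

\end{document}
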